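\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\V}{\mathbb V}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\U}{\mathrm U}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Periods and $(\tau,b)$-factors]{A Local-Global Principle for Periods and the $(\tau,b)$-factors of Cusp Forms on Unitary Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

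\begin{abstract}
Let $\pi$ and $\sigma$ be cuspidal automorphic representations of unitary groups $\U(n)\supset\U(m)$, with arbitrary global Arthur parameters. Let $b(\pi)$ and $b(\sigma)$ be the largest $b$ among their simple factors $(\tau,b)$. For $n-m\ge b(\pi)+b(\sigma)$ we prove that the period of $\pi\otimes\bar\sigma$ over $\U(m)$ is non-zero as soon as a local condition holds at finitely many non-split places. No $L$-value intervenes. For all generic parameters, and for non-generic ones under a hypothesis at the bad places, the period is non-zero if and only if all local $\Hom$ spaces are non-zero.
\end{abstract}
\maketitle

\section{Introduction}

Let $\pi$ and $\sigma$ be irreducible cuspidal automorphic representations of the unitary groups $G_n\supset G_m$ of two Hermitian spaces $V_n\supset V_m$ over a number field. The global branching problem asks when the period
\begin{equation}\label{eq:P}
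\cP(\phi,\varphi)=\int_{[G_m]}\phi(h)\overline{\varphi(h)}\,dh,\qquad \phi\in\pi,\ \varphi\in\sigma,
\end{equation}
is not identically zero. An evident necessary condition is that $\Hom_{G_m(F_v)}(\pi_v,\sigma_v)\ne0$ for all $v$. The question is what global obstruction remains.

Two families of cases are understood. For $n-m=1$ and generic Arthur parameters, the obstruction is a central $L$-value. This is the conjecture of Gan, Gross and Prasad \cite{GGP}, proved in \cite{Zh,BPLZZ,BPCZ} and extended to Bessel periods in \cite{BPC}. For its non-tempered form see \cite{GGP2,HK}. In the second family $\sigma$ is replaced by a character or a theta function. The period is then a Fourier coefficient of a theta lift, and the lift is governed by the standard $L$-function \cite{Ya,GQT}. In this way Jiang and Wu \cite{JW} relate periods over symplectic and Jacobi subgroups of $\mathrm{Sp}_{2n}$ to first occurrences, and so to the factors $(\chi,b)$ of the Arthur parameter. They propose a theory for general factors $(\tau,b)$. For $n-m\ge2$ and a general cusp form $\sigma$, neither multiplicity one nor a theta lift is available.

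Our main result (Thm.~\ref{thm:main}) is that the $(\tau,b)$-factors bound the coranks in which a global obstruction can exist. Write $b(\pi)$ for the largest $b$ such that some $(\tau,b)$ occurs in the parameter of $\pi$. If
\begin{equation}\label{eq:range}
n-m\ge b(\pi)+b(\sigma),
\end{equation}
then $\cP\neq0$ for the given pair $(\pi,\sigma)$, provided that a unitary version of the local condition holds at the bad non-split places. For generic parameters we obtain a complete answer in every corank $n-m\ge2$: the period is non-zero if and only if all local $\Hom$ spaces are non-zero (Thm.~\ref{thm:hasse}). The number field and the signatures are arbitrary, and temperedness is not assumed. The same equivalence holds for arbitrary parameters satisfying \eqref{eq:range}, if at each bad non-split place both components are tempered or one has compactly supported matrix coefficients. We also treat periods over arbitrary anisotropic subgroups (Cor.~\ref{cor:H}), and read off $b(\pi)$ from periods (Cor.~\ref{cor:b}).

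The inequality \eqref{eq:range} has a simple meaning. The $L$-function $L(s,\psi_\pi\times\psi_\sigma^\vee)$ is a product of shifted Rankin--Selberg $L$-functions, and \eqref{eq:range} says that at $s=(n-m)/2$ all their arguments are at least $1$. One corank earlier a central value appears. For generic parameters it is the obstruction of Gan, Gross and Prasad, so the bound cannot be lowered in general. We do not treat the smaller coranks. For non-generic parameters, we do not prove that our local condition is necessary outside the cases above. We work with unitary groups because we need both directions of the global Gan--Gross--Prasad conjecture.

The proof combines three ideas. The first is the method of Burger, Li and Sarnak \cite{BS,BLS}, in the form developed in \cite{HL,Cl,Ve}. Its use for the non-vanishing of central values appears in \cite{Zh}. We apply it to pass to generic parameters in corank two. We apply it again, to an endoscopic representation whose parameter contains those of both $\pi$ and $\sigma$. This produces one cusp form on a large group with non-zero Bessel periods against both. The second idea is a relative trace formula, of the kind studied by Jacquet--Rallis and Liu \cite{Liu}, but for two \emph{different} Bessel subgroups. Their generic intersection is $G_m$, so all regular geometric terms vanish if $\cP=0$. The singular terms are removed by a test function built from Howe's supercuspidal representations \cite{Ho1}, in the spirit of the localised vectors of \cite{NV}. The third idea is to iterate the local Gan--Gross--Prasad law, as Jiang, Liu and Zhang \cite{JLZ} do for wavefront sets. At real places we combine it with first occurrence arguments like those of \cite{P1,SZ,At}.

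Sec.~\ref{sec:notation} states the results that we quote and proves two local lemmas. Sec.~\ref{sec:main} contains the main theorems and deduces them from Props.~\ref{prop:two} and \ref{prop:chain}. The first of these, on corank two, is proved in Sec.~\ref{sec:two}. The second, a local branching law, is proved in Sec.~\ref{sec:local}.

\section{Notation and Basic Facts}\label{sec:notation}

\subsection{Notation}
Let $E/F$ be a quadratic extension of number fields, $\A$ the adeles of $F$, and $[G]=G(F)\backslash G(\A)$. A place $v$ of $F$ is \emph{non-split} if $E_v$ is a field. Hermitian spaces are non-degenerate. Complete $V_m\subset V_n$, $m\geq1$, to a flag of Hermitian spaces $V_k$ of dimension $k$, and put $G_k=\U(V_k)$. By weak approximation we arrange that, at each real non-split place, the sign of the line $V_{k+1}\cap V_k^\perp$ changes at most once as $k$ varies.

A finite set $S$ of non-split places is \emph{large} if it contains the real and dyadic ones and if all data under discussion are unramified at the other non-split places. Thus at those places $E/F$ is unramified, the spaces and inclusions come from self-dual lattices, and the representations are spherical.

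Local representations are smooth, and of Casselman--Wallach type at infinity. We use the same letter for a unitary completion. The symbols $\Res$ and $\Ind$ denote unitary restriction and induction, $\prec$ denotes weak containment, and $\supp$ denotes the support in the unitary dual. Smooth compact induction is $\ind$, parabolic induction is $\times$ or $\rtimes$, and $\xi^*$ is the conjugate dual of $\xi$.

Let $v$ be non-split. An irreducible representation is \emph{almost tempered} if the exponents of its $L$-parameter have absolute value less than $1/2$. It is then equal to its standard module, and its parameter is generic. An irreducible tempered $\tau$ is a summand of $\xi_1\times\dots\times\xi_l\rtimes\delta$, where all factors are discrete series. We call $\delta$ the \emph{core} of $\tau$. Twisting the $\xi_i$ by unitary unramified characters gives the \emph{family} of $\tau$, which is open in the tempered dual. We call $\tau$ \emph{regular} if the $\xi_i$ are characters and $\xi_1,\dots,\xi_l,\xi_1^*,\dots,\xi_l^*$ are distinct. In this case the induced representation is irreducible.

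\subsection{Arthur Parameters}
We use the endoscopic classification \cite{Mok,KMSW,CZ}, whose remaining hypotheses are established in \cite{AGIKMS,HD}.

\smallskip\noindent
(A1) A discrete automorphic representation $\pi$ of a unitary group has a parameter $\psi_\pi=\boxplus_i(\tau_i,b_i)$. Put $b(\pi)=\max b_i$. At a finite split place $w$, the component $\pi_w$ is the representation of the general linear group attached to $\psi_{\pi,w}$. (For groups that are not quasi-split, apply \cite{Mok} to a stable range theta lift, as in \cite{CZ}.) In particular $\pi_w$ is generic if and only if $b(\pi)=1$.

\smallskip\noindent
(A2) If $b(\pi)=1$, then $\pi$ is cuspidal and has multiplicity one. Its local exponents are bounded by a constant less than $1/2$ that depends only on the dimension \cite{MS}. A collection of members of the local Vogan packets of a generic parameter is automorphic if and only if the product of the corresponding characters is trivial on the global component group.

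\subsection{Bessel Periods}
A \emph{Bessel datum} of depth $r$ in a Hermitian space $\V$ is a linearly independent sequence $x=(x_0,\dots,x_r)$ with $\langle x_i,x_j\rangle\ne0$ exactly when $i=j=r$. Let $X$ be its span and put $V_x=X^\perp/(X\cap X^\perp)$, of dimension $\dim\V-2r-1$. Set
\[
H_x=\{g\in\U(\V):gx_i-x_i\in Ex_0+\dots+Ex_{i-1}\text{ for }0\le i\le r\}.
\]
This group maps onto $\U(V_x)$ with unipotent kernel. Fix a non-trivial character $\psi$ of $F\backslash\A$. Put $\nu_x(g)=\psi(\tr_{E/F}\sum_{i\ge1}a_i)$, where $a_i$ is the coefficient of $x_{i-1}$ in $gx_i$. The Bessel period of forms $\Phi$ on $\U(\V)$ and $\phi$ on $\U(V_x)$ is
\[
\mathcal B_x(\Phi,\phi)=\int_{[H_x]}\Phi(h)\overline{\phi(h)\nu_x(h)}\,dh .
\]
Local representations $\rho$ of $\U(\V)$ and $\pi$ of $\U(V_x)$ are \emph{linked} if $\Hom_{H_x}(\rho,\pi\otimes\nu_x)\neq0$. We use this word symmetrically. Depth $0$ is restriction in corank one.

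\smallskip\noindent
(B1) (\cite{GGP,BP1,GI,X1,X2}.) For irreducible $\rho$ and $\pi$ this $\Hom$ space has dimension at most one. At a non-split place, fix the line $Ex_r$ and two almost tempered parameters $N$ and $N'$. Exactly one pair $(\rho,\pi)$ in their Vogan packets is linked. The characters of the component groups attached to $\rho$ and $\bar\pi$ take the values
\[
\epsilon(\tfrac12,N_i\otimes N'^\vee,\psi^E),\qquad \epsilon(\tfrac12,N\otimes N_j'^\vee,\psi^E)
\]
on the constituents $N_i$ and $N_j'^\vee$. Here $\psi^E$ is a character of $E_v/F_v$ determined by the line and the Whittaker data.

Since $\epsilon(\frac12,A\oplus A^*,\psi^E)=1$, there are the following consequences. Irreducible almost tempered $\xi\rtimes\rho_0$ and $\xi'\rtimes\pi_0$ are linked if and only if $\rho_0$ and $\pi_0$ are, whichever has the larger space. A tempered member of a linked pair may be replaced by a regular representation with the same core. Spherical almost tempered representations are linked when all data are unramified.

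\smallskip\noindent
(B2) (\cite[Thm.~7.2.1]{BP2}.) Tempered representations of $G_{k+1}(F_v)$ and $G_k(F_v)$ are linked if and only if $\int_{G_k(F_v)}c\,\bar c'\ne0$ for some matrix coefficients $c$ and $c'$.

\smallskip\noindent
(B3) (\cite[Thm.~1.3.3.1]{BPC}.) Fix the line $Ex_r$ and generic discrete global parameters $R$ and $R'$ of dimensions $M$ and $M-2r-1$. Then $L(\frac12,R\times R'^\vee)\neq0$ if and only if the Bessel period is non-zero on some pair of cuspidal representations, of some relevant pure inner forms, with these parameters.

\subsection{Two Local Lemmas}
In this subsection groups are taken over $F_v$, with $v$ non-split.

\begin{lemma}\label{lem:supp}
Let $\pi$ and $\sigma$ be unitary almost tempered representations of $G_{k+1}$ and $G_{k-1}$. Consider the representations $\Res\pi$ and $\Ind\sigma$ of $G_k$.
\begin{enumerate}
\item Both are tempered. If $\supp\Res\pi$ (resp.\ $\supp\Ind\sigma$) meets a family, then $\pi$ (resp.\ $\sigma$) is linked with every regular representation having the core of that family.
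\item A regular representation of $G_k$ linked with $\pi$ lies in $\supp\Res\pi$. If $\sigma$ is tempered, one linked with $\sigma$ lies in $\supp\Ind\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the positive chamber of $G_j$, where $|t_i|_E\le1$, the modulus characters of minimal parabolic subgroups satisfy $\delta_{G_{j+1}}^{1/2}=\delta_{G_j}^{1/2}\prod|t_i|_E^{1/2}$. Since the exponents are less than $1/2$, the coefficients of $\pi$ restrict to Harish-Chandra Schwartz functions on $G_k$. Likewise the coefficients of $\sigma$ are integrable against the function $\Xi$ of $G_k$. By Plancherel inversion, both spectral measures have continuous densities with respect to the Plancherel measure, given by the integrals in (B2). A non-zero integral gives a link. With (B1) this proves (1), and with (B2) it proves (2) for tempered $\pi$ and $\sigma$.

In general $\pi=\xi\rtimes\pi_0$, where $\pi_0$ is tempered and $\xi$ is an irreducible generic representation of $\GL_d(E_v)$ with exponents in $(0,\frac12)$. Let $P_d\supset N_d$ be the mirabolic and the maximal unipotent subgroup. The Kirillov models of $\xi$ and of its Hermitian dual contain $\mathcal K=\ind_{N_d}^{P_d}\psi$ \cite{BZ,Ke}. The invariant pairing between them is integration over $N_d\backslash P_d$, by analytic continuation from the unitary case \cite[App.~A]{FLO}.

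The isotropic $d$-spaces not contained in $V_k$ form an open dense $G_k$-orbit, whose stabiliser acts on $\xi$ through $P_d$. Consider the sections with compact support in this orbit and values in $\mathcal K\otimes\pi_0$. They form a $G_k$-module $\mathcal M$ that embeds both in $\pi$ and in its Hermitian dual. Neither $\mathcal M$ nor the resulting pairing on $\mathcal M$ depends on $\xi$. If $\xi$ is replaced by a tempered $\xi^0$ in general position, then $\mathcal M$ is dense in $\pi^0=\xi^0\rtimes\pi_0$. So the coefficients of a dense subspace of $\Res\pi^0$ are coefficients of $\Res\pi$, and $\Res\pi^0\prec\Res\pi$. By (B1), $\pi$ and $\pi^0$ have the same links.
\end{proof}

\begin{lemma}\label{lem:nbhd}
Let $\tau$ be regular, let $N_0$ be the parameter of its core, and let $\vartheta<1/2$. In some neighbourhood of $\tau$ in the unitary dual, every representation with exponents at most $\vartheta$ has a parameter $N_0\oplus\bigoplus_i(\xi_i\oplus\xi_i^*)$, where the $\xi_i$ and $\xi_j^*$ are distinct quasi-characters.
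\end{lemma}

\begin{proof}
Let $\tau_j\to\tau$, with exponents at most $\vartheta$. The infinitesimal characters converge; in the $p$-adic case these are the cuspidal supports, which determine the semisimplified parameters. Along a subsequence the parameters therefore converge, constituent by constituent, to an almost tempered parameter with the infinitesimal character of $\tau$. The only such parameter is that of $\tau$. It is multiplicity free, so for large $j$ the involution $*$ permutes the constituents for $\tau_j$ as it does those for $\tau$. Conjugate self-dual constituents are isolated, and hence eventually constant.
\end{proof}

\section{Periods and the Main Theorems}\label{sec:main}

\subsection{Passage to Generic Parameters}
Let $\pi$ be cuspidal on $G_n$, and let $G'$ be the unitary group of a subspace or an overspace of $V_n$. In the first case let $\cL(\pi)\subset L^2([G'])$ be the closed span of the restrictions of the forms in $\pi$. In the second case let it be the closed span of the Poincar\'e series
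\[
\Theta_{f,\phi}(g)=\int_{[G_n]}\phi(h)\sum_{\gamma\in G'(F)}f(h^{-1}\gamma g)\,dh,\qquad f\in C_c^\infty(G'(\A)).
\]
These are square-integrable because $\phi$ decays rapidly. For $G_m\subset G'\subset G_n$, unfolding gives $\langle\phi|_{[G']},\Theta_{f,\varphi}\rangle=\cP(R(\bar f)\phi,\varphi)$, where $R$ is right translation. Hence
\begin{equation}\label{eq:trans}
\cP\ne0\text{ on }(\pi,\sigma)\iff\cL(\pi)\text{ is not orthogonal to }\cL(\sigma).
\end{equation}

\begin{prop}\label{prop:BS}
Suppose that the space of $G'$ has dimension $k\ge2$ and that $j=|k-n|\ge\max(1,b(\pi)-1)$. Let $S$ be large, and let $T$ be $\Res$ or $\Ind$ as appropriate. Then
\[
T\pi_S\prec\bigoplus\pi'_S,
\]
where $\pi'$ runs over the cuspidal subrepresentations of $\cL(\pi)$ with $b(\pi')=1$ that are spherical at all non-split places outside $S$.

If $b(\pi)=1$ and $\pi$ is unramified at a finite split place $w$, one may also require $\pi'_w$ to be an unramified twist of any given supercuspidal representation.
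\end{prop}

\begin{proof}
We first choose a Bernstein component at a split place $w$ where $\pi$ is unramified. By (A1), $\pi_w$ is the product of unramified characters $\chi_i\circ\det$ of groups $\GL_{a_i}(F_w)$. Here $\max a_i=b(\pi)$, and the $\chi_i$ have exponents in $(-\frac12,\frac12)$.

Let $\mathsf T$ be smooth restriction from $\GL_e$ to $\GL_{e-1}$, or compact induction to $\GL_{e+1}$. For smooth $\alpha$, the module $\mathsf T\alpha$ has a finite filtration with quotients
\[
|\det|^{1/2}\alpha^{(i)}\times\Gamma_{i-1}\ \ (i\ge1),\qquad\text{respectively}\qquad|\det|^{1/2}\alpha^{(i)}\times\Gamma_{i+1}\ \ (i\ge0).
\]
Here $\alpha^{(i)}$ is the derivative and $\Gamma_i$ is the Gelfand--Graev representation of $\GL_i$. For restriction this is the Bernstein--Zelevinsky filtration \cite{BZ,Pr}. For induction, first induce to the mirabolic subgroup, take the Fourier transform on its unipotent radical, and then use the same filtration of $\alpha$.

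By the Leibniz rule, $\mathsf T^j\pi_w$ has a finite filtration with quotients $\beta\times B$. Here $B$ is smooth, and $\beta$ is a product of unramified characters of groups $\GL_{a_i'}$ with $a_i'\ge a_i-j$. Let $d$ be the number of $i$ with $a_i=j+1$. Every $\beta$ has degree at least $d$. The only one of degree $d$ is the irreducible generic representation $\beta_0=\times_{a_i=j+1}\chi_i$. Taking highest derivatives at each step shows that $\beta_0\times\Gamma_{k-d}$ is a subquotient. Also $d\le n/(j+1)<k$.

Choose a supercuspidal $\kappa$ of $\GL_{k-d}(F_w)$, ramified if $k-d=1$. Let $e$ be the projector onto the Bernstein component of $\beta_0\times\kappa$. Then $e\mathsf T^j\pi_w\ne0$. In this component $\kappa$ must come from $B$, which forces $\beta=\beta_0$. So $e\mathsf T^j\pi_w$ is killed by a power of the ideal, in the Bernstein centre, of the curve
\[
C=\{\beta_0\times\kappa|\det|^s:s\in\mathbb C\}.
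\]
It follows that the spectrum of $e\cL(\pi)$ at $w$ lies in $C$. Along a parameter of the continuous spectrum of $G'$, two parts of the cuspidal support at $w$ move in opposite directions. Only one part moves along $C$, so $C$ has measure zero for the continuous spectrum. Thus $e\cL(\pi)$ is discrete. Its constituents are generic at $w$, so they are cuspidal with $b=1$. If $b(\pi)=1$, then $d=0$ and $\kappa$ is arbitrary.

It remains to approximate the positive definite functions of $T\pi_S$. We use vectors fixed by $e$ and by the hyperspecial subgroups at the non-split places outside $S$. Let $u\neq w$ be another finite split place where all data are unramified, and let $\phi\in\pi$ be spherical at $u$.

Suppose $T=\Res$. For $h\in G'(F_S)$ put $Q=\bar\phi\cdot R(h)\phi$. Let $\mu$ be a symmetric spherical probability measure on $G_n(F_u)$ whose compact support contains $1$ and generates the group. The functions $R(\mu)^{2i}Q$ are uniformly bounded and equicontinuous. They converge in $L^2$, hence pointwise, to a $G_n(F_u)$-invariant function. By strong approximation the limit factors through $\det$, so it has the same mean on $[G']$ as on $[G_n]$. With probability measures on both quotients, we get
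\[
\langle\pi(h)\phi,\phi\rangle=\lim_{i\to\infty}\int\langle R(hg)\phi,R(g)\phi\rangle_{[G']}\,d\mu^{*2i}(g).
\]
This is the required approximation.

Suppose $T=\Ind$. Put $f_g(x)=\int f(xyg)\overline{f(y)}\,dy$. Then
\[
\langle R(g)\Theta_{f,\phi},\Theta_{f,\phi}\rangle=\iint_{[G_n]^2}\phi(h)\overline{\phi(h')}\sum_{\gamma\in G'(F)}f_g(h^{-1}\gamma h')\,dh\,dh'.
\]
Let $f_u$ be the $L^2$-normalised characteristic function of the product of $G_n(\mathcal O_u)$ with a principal congruence subgroup of $G'(F_u)$, and let the level tend to infinity. By dominated convergence only the terms with $\gamma\in G_n(F)$ survive. Up to a positive constant, their sum is the coefficient of $\Ind\pi^u$ at the vector defined by $f^u$ and $\phi$. Such vectors span a dense subspace.
\end{proof}

\begin{cor}\label{cor:b}
Let $2\le m<n$. There is a cuspidal $\sigma$ of $G_m$ with $b(\sigma)=1$ and $\cP\ne0$ on $(\pi,\sigma)$ if and only if $n-m\ge b(\pi)-1$.
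\end{cor}

\begin{proof}
Sufficiency is contained in Prop.~\ref{prop:BS}. If $j=n-m<b(\pi)-1$, every $\beta$ above has some $a_i'\ge2$. Then $\mathsf T^j\pi_w$ has no generic subquotient.
\end{proof}

\subsection{The Local-Global Principle}
From now on $\pi$ and $\sigma$ are irreducible cuspidal representations of $G_n$ and $G_m$, and $S$ is large for them and for the flag.

\begin{defn}
Let $m<k<n$. The pair $(\pi_v,\sigma_v)$ is \emph{unitarily distinguished at level $k$} if the representations $\Res\pi_v$ and $\Ind\sigma_v$ of $G_k(F_v)$ have a common point in their supports.
\end{defn}

This holds, for example, if there is a non-zero bounded intertwining operator $\Res\pi_v\to\Ind\sigma_v$. By Frobenius reciprocity, the same condition in the smooth category is $\Hom_{G_m(F_v)}(\pi_v,\sigma_v)\neq0$.

\begin{thm}\label{thm:main}
Assume that $n-m\ge b(\pi)+b(\sigma)$, and fix $k$ with $m+b(\sigma)\le k\le n-b(\pi)$. If $(\pi_v,\sigma_v)$ is unitarily distinguished at level $k$ for every $v\in S$, then the period \eqref{eq:P} is non-zero.
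\end{thm}

\begin{thm}\label{thm:hasse}
Assume that $n-m\ge b(\pi)+b(\sigma)$ and that one of the following holds.
\begin{enumerate}
\item Both $\pi$ and $\sigma$ have generic parameters.
\item At each $v\in S$, either $\pi_v$ and $\sigma_v$ are tempered, or one of them has compactly supported matrix coefficients.
\end{enumerate}
Then the period \eqref{eq:P} is non-zero if and only if $\Hom_{G_m(F_v)}(\pi_v,\sigma_v)\ne0$ for all $v$. It suffices to check this for $v\in S$.
\end{thm}

The proofs rest on two propositions, which are established in Secs.~\ref{sec:two} and \ref{sec:local}.

\begin{prop}\label{prop:two}
Let $m=n-2$ and $b(\pi)=b(\sigma)=1$. Suppose that for each $v\in S$ some regular representation $\tau_v$ of $G_{n-1}(F_v)$ is linked with both $\pi_v$ and $\sigma_v$. Then $\cP\ne0$.
\end{prop}

\begin{prop}\label{prop:chain}
Let $v$ be non-split, let $n-m\geq2$, and let $\pi_v$ and $\sigma_v$ be unitary and almost tempered. Then $\Hom_{G_m(F_v)}(\pi_v,\sigma_v)\ne0$ if and only if there are regular representations $\tau_k$ of $G_k(F_v)$ such that neighbours in the sequence $\pi_v,\tau_{n-1},\dots,\tau_{m+1},\sigma_v$ are linked.
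\end{prop}

\begin{proof}[Proof of Thm.~\ref{thm:main}]
Apply Prop.~\ref{prop:BS} to $\pi$ with $G'=G_{k+1}$, and to $\sigma$ with $G'=G_{k-1}$. If $k+1=n$, then $b(\pi)=1$ and we simply take $\pi'=\pi$. Similarly $\sigma'=\sigma$ if $k-1=m$. Restriction and induction preserve weak containment. So on $G_k(F_S)$ we have
\begin{equation}\label{eq:weak}
\Res\pi_S\prec\bigoplus\Res\pi'_S,\qquad\Ind\sigma_S\prec\bigoplus\Ind\sigma'_S.
\end{equation}
By Lemma~\ref{lem:supp}(1), all these representations are tempered.

Let $\tau_S$ be a common point of the supports of the two left-hand sides. Its family is open, so it meets $\supp\Res\pi'_S$ for some $\pi'$ and $\supp\Ind\sigma'_S$ for some $\sigma'$. By Lemma~\ref{lem:supp}(1), a regular representation with the core of $\tau_v$ is linked with both $\pi'_v$ and $\sigma'_v$. Prop.~\ref{prop:two} shows that $(\pi',\sigma')$ has a non-zero period. Since $\sigma'\subset\cL(\sigma)$, so has $(\pi',\sigma)$, by \eqref{eq:trans}. Since $\pi'\subset\cL(\pi)$, so has $(\pi,\sigma)$.
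\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:hasse}]
Necessity is clear. Assume that the $\Hom$ spaces are non-zero for $v\in S$.

In case (1) take $k=m+1$, and take the sequence of Prop.~\ref{prop:chain} at each $v\in S$. Repeated use of Lemma~\ref{lem:supp}(2) gives $\tau_{m+1}\prec\Res\pi_v$. The preceding proof now applies with $\sigma'=\sigma$, since it needs only the link between $\tau_{m+1}$ and $\sigma_v$.

In case (2) we verify the hypothesis of Thm.~\ref{thm:main}. If both components are tempered, Prop.~\ref{prop:chain} and Lemma~\ref{lem:supp}(2) put $\tau_k$ in both supports. Otherwise one of the two is a direct summand of the space of compactly supported functions on its group. A non-zero $\Hom$ space then gives coefficients with $\int_{G_m(F_v)}c_\pi\bar c_\sigma\ne0$.

Suppose that $c_\sigma$ has compact support, and regard $c=\bar c_\sigma$ as a measure on $G_k(F_v)$. Since $\pi_v(c)\neq0$, we have $\tau(c)\ne0$ for some $\tau\in\supp\Res\pi_v$. This $\tau$ is tempered by \eqref{eq:weak}, which used no local hypothesis. Hence $\tau$ is weakly contained in the closure of $L^2(G_k(F_v))*c$, and so in $\Ind\sigma_v$. If $c_\pi$ has compact support, take $c=\bar c_\pi|_{G_k(F_v)}$ and exchange the roles of $\Res\pi_v$ and $\Ind\sigma_v$.
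\end{proof}

The smaller group need not be unitary, or even reductive.

\begin{cor}\label{cor:H}
Let $3\le k\le n-b(\pi)$. Let $H\subset G_{k-1}$ be any algebraic subgroup with $[H]$ compact, and let $\eta\subset L^2([H])$ be irreducible. Assume that at one finite split place $w$, the representation $\ind\eta_w$ of $G_{k-1}(F_w)$ has a non-zero supercuspidal component. Let $S$ be large for $\pi$, $\eta$ and the flag. If $\Res\pi_v$ and $\Ind\eta_v$ have a common point of support on $G_k(F_v)$ for every $v\in S$, then $\pi\otimes\bar\eta$ has a non-zero period over $H$.
\end{cor}

\begin{proof}
The Poincar\'e series argument in Prop.~\ref{prop:BS} applies to $(H,\eta)$, with $e$ the projector onto that supercuspidal component. The rest of the proof of Thm.~\ref{thm:main} is unchanged.
\end{proof}

\section{Non-vanishing of Periods in Corank Two}\label{sec:two}

We prove Prop.~\ref{prop:two}. Put $r=n$ and $M=n+2r+1$. Let $\V$ be the sum of $V_{n-1}$ and $r+1$ hyperbolic planes, and put $G=\U(\V)$. The $M$-dimensional space $\V$ contains Bessel data $x$ of depth $r$ and $y$ of depth $r+1$, with $V_x=V_n$ and $V_y=V_m$. The set
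\[
G^{\mathrm{reg}}=\{g\in G:\det(\langle x_i,gy_j\rangle)_{0\le i,j\le r}\text{ is invertible}\}
\]
is stable under $H_x$ on the left and $H_y$ on the right.

\subsection{A Local Test Function}

\begin{lemma}\label{lem:test}
Let $w$ be a finite split place, with residue field of order $q>2r+2$, at which $\pi$ and $\sigma$ are unramified. There are a compact open subgroup $K_1\subset G(F_w)$, a character $\theta$ of $K_1$, and $g_x,g_y\in G(F_w)$ with the following properties.
\begin{enumerate}
\item $g_xK_1g_y^{-1}\subset G^{\mathrm{reg}}(F_w)$.
\item An irreducible representation $\kappa$ containing $\theta$ is supercuspidal, and it contains $\theta$ exactly once, say on the vector $v_\theta$.
\item The space $\Hom_{H_x}(\kappa,\pi_w\otimes\nu_x)$ is spanned by a map that does not vanish on $\kappa(g_x)v_\theta$. The same holds for $y$, $\sigma_w$ and $g_y$.
\end{enumerate}
\end{lemma}

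\begin{proof}
Let $\varpi$ be a uniformiser of $\mathcal O=\mathcal O_w$. Let $L/F_w$ be the unramified extension of degree $M$, with $\mathcal O_L=\mathcal O[t]$. Define a linear form $\lambda$ on $L$ by $\lambda(t^j)=0$ for $0\le j<M-1$ and $\lambda(t^{M-1})=1$. The pairing $\lambda(ab)$ is perfect on $\mathcal O_L$. We use it to identify $\V_w$ with $L\oplus L$ and $G(F_w)$ with $\GL_{F_w}(L)$. Take a character $\psi_0$ of $F_w$ of conductor $\mathcal O$, and set
\[
K_1=1+\varpi\,\mathrm{End}_{\mathcal O}(\mathcal O_L),\qquad\theta(g)=\psi_0\bigl(\varpi^{-2}\tr(t(g-1))\bigr).
\]
By \cite{Ho1}, the irreducible representations containing $\theta$ are compactly induced from the characters of $L^\times K_1$ that extend $\theta$, and they satisfy (2).

We have $n+2r=m+2(r+1)=M-1$. So for $z\in\mathcal O_L^\times$ the vectors
\[
x_i'=(t^i,t^{n+i})\ \ (0\le i\le r),\qquad y_j'=(zt^j,z^{-1}t^{m+j})\ \ (0\le j\le r+1)
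\]
are Bessel data. Put $D(u)=\det(\lambda(ut^{i+j}))_{0\le i,j\le r}$. The two components of $\det(\langle x_i',y_j'\rangle)_{i,j\le r}$ are $D(zt^n)$ and $D(z^{-1}t^m)$. The $2r+1$ linear forms occurring in $D$ are independent modulo $\varpi$. So $D$ is a non-zero polynomial of degree $r+1$ on the residue field of $L$, and it has at most $(r+1)q^{M-1}$ zeros there, including $0$. We may therefore choose $z$ so that both components are units. They remain units when $y'$ is moved by $K_1$.

Let $W$ be the span of $t^{-n},\dots,t^{-1}$. Consider the ordered block decomposition
\[
L=\langle1\rangle\oplus\dots\oplus\langle t^{r-1}\rangle\oplus(\langle t^r\rangle\oplus W)\oplus\langle t^{r+1}\rangle\oplus\dots\oplus\langle t^{2r}\rangle .
\]
The group $H_{x'}$ is the semidirect product of $\GL(W)$ with the unipotent radical of the corresponding upper triangular parabolic subgroup. Below the block diagonal, multiplication by $t$ has only the entries $t^i\mapsto t^{i+1}$ for $0\le i<2r$. Its compression $t_W$ to $W$ is nilpotent. Hence for $g\in H_{x'}$,
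\[
\tr(t(g-1))=\tr(t_W(g_W-1))+\sum_{i=0}^{2r-1}g_{i,i+1},
\]
where $g_{i,i+1}$ is the coefficient of $t^i$ in $gt^{i+1}$.

Rescaling the $x_i'$ by elements of $E_w^\times$ changes neither $H_{x'}$ nor the invertibility of the determinant above. Rescale so that $x'_r$ has the length of $x_r$ and $\nu_{x'}(g)=\psi_0(\varpi^{-2}\sum g_{i,i+1})$. By Witt's theorem $x=g_xx'$ for some $g_x$. On $H_{x'}\cap K_1$ we now have
\[
\theta=\nu_{x'}\theta_W,\qquad\theta_W(g)=\psi_0\bigl(\varpi^{-2}\tr(t_W(g_W-1))\bigr).
\]
Since $t_W$ is a nilpotent shift, $\theta_W$ is trivial on the intersection of $K_1$ with a Borel subgroup of $\GL(W)$. So it occurs in the irreducible unramified principal series $\pi_w$.

The group $H_{x'}$ fixes $1\in L$, so $H_{x'}\cap L^\times K_1=H_{x'}\cap K_1$. By Mackey theory, $v_\theta$ generates a direct summand $\ind_{H_{x'}\cap K_1}^{H_{x'}}\theta$ of $\kappa|_{H_{x'}}$. Frobenius reciprocity gives a map $\kappa\to\pi_w\otimes\nu_{x'}$ that is non-zero on $v_\theta$. With multiplicity one, this proves (3) for $x$.

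Multiplication by $z$ normalises $K_1$ and fixes $\theta$. So the same argument applies to $y'$, with $(m,r+1)$ in place of $(n,r)$, and gives $g_y$. Property (1) follows from the choice of $z$.
\end{proof}

\subsection{A Cusp Form with Two Bessel Periods}

\begin{prop}\label{prop:rho}
For a suitable $w$ as in Lemma~\ref{lem:test}, there is a cuspidal representation $\rho$ of $G$ such that $\rho_w$ contains $\theta$, the period $\mathcal B_x$ is non-zero on $(\rho,\pi)$, and the period $\mathcal B_y$ is non-zero on $(\rho,\sigma)$.
\end{prop}

\begin{proof}
At the non-split places outside $S$ let $\tau_v$ be regular and spherical. By (B1) it is linked with $\pi_v$ and $\sigma_v$. So we may enlarge $S$ until it is also large for $x$, $y$ and $\psi$. For every non-split $v$ let $\delta_v$ be the core of $\tau_v$. Choose a regular representation of $G(F_v)$ with core $\delta_v$, spherical if $v\notin S$, and let $N_v$ be its parameter. By (B1) this representation is linked with both $\pi_v$ and $\sigma_v$.

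Let $\Phi$ be a conjugate self-dual cuspidal representation of a general linear group over $E$, of sign $(-1)^{n-1}$. Put
\[
\epsilon(\Phi)=\prod_{v\text{ non-split}}\epsilon(\tfrac12,\Phi_v\otimes N_v^\vee,\psi_v^E).
\]
By the product formula, this sign does not depend on the character $\psi^E$ of $\A_E/(E+\A)$, and it is unchanged on passing to duals. Fix a global line and a generic discrete parameter $\boxplus\Phi_i$ of dimension congruent to $n$ modulo $2$. At each non-split place take the member of its packet that is linked with a member of the packet of $N_v$. By (A2) and (B1),
\begin{equation}\label{eq:amf}
\text{these members are automorphic}\iff\epsilon(\Phi_i)=1\text{ for all }i.
\end{equation}
In particular $\epsilon(\Phi)=1$ for every constituent $\Phi$ of $\psi_\pi$ or $\psi_\sigma$.

We claim that $\epsilon(\chi)=1$ for infinitely many Hecke characters $\chi$ of sign $(-1)^{n-1}$. The compact group $\prod_{v\text{ non-split}}\U(1)(F_v)$ embeds in $[\U(1)]$. So the components of $\chi$ at all non-split places may be prescribed, with almost all of them unramified.

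If $M$ is odd, the factor of $\epsilon(\chi)$ at $v\notin S$ is $\epsilon(\frac12,\chi_v,\psi_v^E)$. It changes sign with the parity of the conductor of $\chi_v$, which proves the claim. If $M$ is even, the factors at $v\notin S$ are $1$. At a finite $v\in S$ take $\chi_v$ highly ramified. By Deligne's stability theorem the factor then depends on $N_v$ only through $\det N_v$, which has the form $\mu\mu^*$. It therefore equals the factor for $\mu\oplus\mu^*\oplus1^{M-2}$, which is $1$. At a real $v\in S$ take $\chi_v$ of large weight. The factor is then a product of an even number of equal signs. This proves the claim.

Let $\Psi$ be the sum of the distinct constituents of $\psi_\pi$ and $\psi_\sigma$, together with enough further such characters to reach dimension $M+1$. By \eqref{eq:amf} there are Hermitian spaces $\V'\subset\V''$ of dimensions $M$ and $M+1$, and a cuspidal representation $\Sigma$ of $\U(\V'')$ with parameter $\Psi$. At each non-split $v$, the component $\Sigma_v$ is linked with a regular representation of $\U(\V'_v)$ with parameter $N_v$. By Lemma~\ref{lem:supp}(2), that representation lies in $\supp\Res\Sigma_v$.

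Let $S'\supset S$ be large for these data, and choose $w$ so that $\Sigma_w$ is also unramified. Prop.~\ref{prop:BS} and Lemma~\ref{lem:nbhd} give a cuspidal $\rho'\subset\cL(\Sigma)$ on $\U(\V')$ whose parameter $\Psi'$ is generic and has these properties:
\begin{itemize}
\item $\rho'_w$ contains $\theta$;
\item $\Psi'_v$ is unramified at the non-split places outside $S'$;
\item for $v\in S'$, the parameter $\Psi'_v$ is the sum of the parameter of $\delta_v$ and of pairs $\xi_{v,i}\oplus\xi_{v,i}^*$ of distinct quasi-characters.
\end{itemize}
By (B3), $L(\frac12,\Psi'\times\Psi^\vee)\ne0$. Each factor of this $L$-function is holomorphic at $\frac12$. So
\[
L(\tfrac12,\Psi'\times\psi_\pi^\vee)\neq0\qquad\text{and}\qquad L(\tfrac12,\Psi'\times\psi_\sigma^\vee)\ne0.
\]

Now use (B3) in the other direction, with the line $Ex_r$. It gives a cuspidal pair $(\rho_1,\pi_1)$ with parameters $(\Psi',\psi_\pi)$ and non-zero Bessel period. The uniqueness in (B1) identifies its local components. We find $\pi_{1,v}=\pi_v$ for all $v$. We find $\rho_{1,v}=(\times_i\xi_{v,i})\rtimes\delta_v$ for $v\in S'$, and $\rho_{1,v}$ is spherical at the other non-split places. So the spaces are $\V$ and $V_n$, and $\pi_1=\pi$ by multiplicity one. The same argument for $\sigma$ gives a representation $\rho_2$ with the same local components as $\rho_1$. By (A2), $\rho_1=\rho_2$.
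\end{proof}

\subsection{The Trace Formula}
Let $\mathcal V$ be the $(K_1,\theta)$-eigenspace of $L^2([G])$. By Lemma~\ref{lem:test}(2) it is cuspidal, and each cuspidal representation contributes at most one irreducible $G(\A^w)$-module to it. By (A1) and (A2) these modules are pairwise inequivalent.

For $f_1\in C_c^\infty(G(\A^w))$ and $\phi\in\pi$, the linear form $\Phi\mapsto\mathcal B_x(R(f_1)R(g_x)\Phi,\phi)$ is bounded on $\mathcal V$, because $\phi$ decays rapidly. Let $\Theta_x\in\mathcal V$ represent it. Define $\Theta_y$ similarly from $f_2$, $g_y$ and $\varphi\in\sigma$. The closed spans of the $\Theta_x$ and of the $\Theta_y$ are $G(\A^w)$-stable. By Prop.~\ref{prop:rho} and Lemma~\ref{lem:test}(3), neither is orthogonal to $\rho\cap\mathcal V$. Since $\mathcal V$ is multiplicity free, both contain it. So for some choice of data,
\begin{equation}\label{eq:rtf}
0\ne\langle\Theta_y,\Theta_x\rangle=\int_{[H_x]}\int_{[H_y]}\sum_{\gamma\in G(F)}f(h^{-1}\gamma h')\,\overline{(\phi\nu_x)(h)}\,(\varphi\nu_y)(h')\,dh'\,dh .
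\end{equation}
Here $f^w=f_1*f_2^*$, and $f_w$ is supported on $g_xK_1g_y^{-1}$. The expression converges absolutely, since the kernel of $|f|$ has moderate growth. By Lemma~\ref{lem:test}(1), only $\gamma\in G^{\mathrm{reg}}(F)$ contribute.

Fix such a $\gamma$, and let $Y$ be the span of $\gamma y$. The isotropic space $Y_0$ spanned by $\gamma y_0,\dots,\gamma y_r$ is in perfect duality with $X$. So $X\oplus Y_0$ is non-degenerate. Adding an element of $Y_0$ to $\gamma y_{r+1}$ makes it orthogonal to $X\oplus Y_0$, without changing its length. Thus $X+Y$ is non-degenerate of dimension $2r+3$, and $Z=(X+Y)^\perp$ has dimension $m$. The natural map $Z\to V_{\gamma y}\cong V_m$ is an isometry, and $Z\to V_x=V_n$ is an isometric embedding.

The stabiliser $H_x\cap\gamma H_y\gamma^{-1}$ is the direct product of $\U(Z)$ with a unipotent subgroup of $\U(X+Y)$. Both Bessel characters are trivial on $\U(Z)$. So the double coset of $\gamma$ contributes to \eqref{eq:rtf} a term with an inner integral over $[\U(Z)]$ of translates of $\bar\phi$ and $\varphi$. By Witt's theorem, the embedding $V_m\cong Z\to V_n$ is $G_n(F)$-conjugate to the given one. The inner integral is therefore a value of $\overline{\cP}$. If $\cP=0$, every term in \eqref{eq:rtf} vanishes, which is absurd. This proves Prop.~\ref{prop:two}.

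\section{On the Local Branching Law}\label{sec:local}

We prove Prop.~\ref{prop:chain}, omitting $v$ from the notation. A sequence of links gives a non-zero map $\pi\to\sigma$ by composition. We assume that $\Hom_{G_m}(\pi,\sigma)\ne0$ and construct the sequence.

\subsection{The $p$-adic Case}
A \emph{standard module} with tempered part $\pi_0$ is a representation $\xi_1\times\dots\times\xi_l\rtimes\pi_0$. Here $\pi_0$ is irreducible tempered, and the $\xi_i$ are essentially square-integrable with exponents $e_1\ge\dots\ge e_l\ge0$. We use two known results.
\begin{enumerate}
\item[(a)] If standard modules of $G_{k+1}$ and $G_k$ have a non-zero $G_k$-invariant sesquilinear pairing, then their tempered parts are linked. They need not be irreducible. See \cite[Sec.~9]{GI}, following \cite{MW}.
\item[(b)] For compact open $K\subset G_{k+1}$ and $K'\subset G_k$, the space $C_c(K'\backslash G_{k+1}/K)$ is finitely generated over the tensor product of the two Hecke algebras \cite{AAG}. It is then finitely generated over $\fZ_{k+1}\otimes\fZ_k$, where $\fZ_j$ is the Bernstein centre of $G_j$.
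\end{enumerate}

\begin{lemma}\label{lem:extreme}
Let $C\neq0$ be a representation of $G_k$ of finite length. There are standard modules $\Delta_1$ and $\Delta_2$ with the same square-integrable tempered part, a non-zero map $\Delta_1\to C$, and a non-zero invariant sesquilinear pairing of $C$ with $\Delta_2$.
\end{lemma}

\begin{proof}
Let $\lambda$ have maximal length among the Langlands exponents of the constituents of $C$. Take a minimal standard parabolic subgroup $P$ among those for which the Jacquet module $r_{\bar P}(C)$ has a non-zero summand $D$ with real central exponent $\lambda$. By the maximality of $\lambda$, the constituents of $D$ are tempered up to the twist by $\lambda$. Indeed, an exponent violating temperedness would force a constituent of $C$ to have a longer Langlands exponent. By the minimality of $P$ and Casselman's criterion, these constituents are essentially square-integrable.

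There are no extensions between inequivalent representations of this kind. So some irreducible $\eta$ is both a submodule and a quotient of $D$. Second adjointness gives a non-zero map $I_P(\eta)\to C$, and Frobenius reciprocity gives a non-zero map $C\to I_{\bar P}(\eta)$. Take $\Delta_1=I_P(\eta)$, and let $\Delta_2$ be the Hermitian dual of $I_{\bar P}(\eta)$.
\end{proof}

Suppose that $k>m$ and that $\Delta$ is a standard module of $G_{k+1}$ with $\Hom_{G_m}(\Delta,\sigma)\ne0$. We start from $\Delta=\pi$. The centres $\fZ_k,\dots,\fZ_m$ act on $\Delta$, commuting with one another and with $G_m$. So they act on the non-zero space $(\Delta\otimes\sigma^\vee)_{G_m}$. Project onto one Bernstein component for each group, in such a way that the result is non-zero. By repeated use of (b), this is a finitely generated module over the tensor product of the centres. It therefore has a one-dimensional quotient.

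We obtain a non-zero map $\Delta\to\sigma$ that is an eigenvector for $\fZ_k$. Let $C$ be the image of $\Delta$ in the smooth induction of $\sigma$ to $G_k$. The centre $\fZ_k$ acts on $C$ by a character, and $C$ is admissible by (b). So $C$ has finite length, and Lemma~\ref{lem:extreme} applies.

Let $\delta_k$ be the tempered part of $\Delta_1$ and $\Delta_2$. By (a) it is linked with the tempered part of $\Delta$. Also $\Hom_{G_m}(\Delta_1,\sigma)\ne0$, so we may continue with $\Delta_1$ in place of $\Delta$. At the last step, (a) links $\delta_{m+1}$ with the tempered part of $\sigma$. By (B1), regular representations $\tau_k$ with cores $\delta_k$ form the required sequence.

\subsection{The Real Case}
If $V_k$ has signature $(p,q)$, put $d_k=p-q$. Let $y\equiv D\equiv t\pmod 2$. We say that a representation \emph{occurs in $(y,D,t)$} if it is a quotient of the Weil representation attached to the splitting character $(z/|z|)^y$ and to a skew-Hermitian space of dimension $D$ and signature difference $t$.

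\begin{lemma}\label{lem:occ}
If $\pi$ occurs in $(y,D,t)$ and $\sigma$ occurs in $(y',D',t')$, then
\[
|t-t'|\le\max(|y-y'|,\ D+D'-2m).
\]
\end{lemma}

\begin{proof}
Put $c=n-m$. The Weil representation of $G_n$ for $(y',D'+2c,t')$ is the tensor product of the one for $(y',D',t')$ with $\mathcal S(V_n^c)$. Restrict functions to the closed orbit of a basis of $V_m^\perp$. This maps it onto the Schwartz induction of $\sigma$ from $G_m$ to $G_n$, which maps onto $\pi$. So $\pi$ occurs in $(y',D'+2c,t')$. Since $\pi$ is unitary, the trivial representation of $G_n$ occurs in $(y-y',D+D'+2c,t-t')$.

The trivial $K$-type must then occur in the joint harmonics \cite{Ho2}. Suppose that $|t-t'|>|y-y'|$. Relative to the vacuum vector, this $K$-type has non-zero weights of opposite signs on $\U(p)$ and $\U(q)$. The correspondence of $K$-types \cite[Lemma~1.4.5]{P1} then requires the skew-Hermitian space to have Witt index at least $n$. This means $D+D'+2c-|t-t'|\ge2n$.
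\end{proof}

The representation $\pi$ is irreducibly induced from characters and a limit of discrete series. The latter is described by integers $y_1\ge\dots\ge y_l$ congruent to $n-1$ modulo $2$, which are twice its Harish-Chandra parameter, and by signs $\varepsilon_i$. The signs alternate along equal entries and have sum $d_n$. Put
\[
h_\pi(y)=\sum_i\varepsilon_i\sgn(y_i-y)\quad(y\equiv n),\qquad h_\pi(y_i)=h_\pi(y_i+1)+\varepsilon_i,
\]
where in the second formula $i$ is the first index with the given value. We need two known facts.
\begin{enumerate}
\item[(c)] The representation $\pi$ occurs in $(y,n,h_\pi(y))$ for $y\equiv n$, and in $(y_i,n-1,h_\pi(y_i))$. This is Paul's description of the correspondence in equal and almost equal rank \cite{P1,P2}; see also \cite{At} and \cite[Thm.~4.1]{Ic}.
\item[(d)] Almost tempered representations of $G_{k+1}$ and $G_k$, with data $(y_i,\varepsilon_i)$ and $(y_j',\varepsilon_j')$, are linked if and only if the signs $\varepsilon_i$ and $-\varepsilon_j'$ alternate when all the integers are put in decreasing order. This is the explicit form of (B1) \cite{He,X1}.
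\end{enumerate}

Consider the sites $(y,k)\in\mathbb Z^2$ with $m\le k\le n$ and $y\equiv k\pmod2$, with the distance $\max(|y-y'|,|k-k'|)$. We prescribe a function $h$ at some of them.
\begin{itemize}
\item For each occurrence $(y,D,t)$ of $\pi$ listed in (c), put $h(y,D)=t$.
\item For each such occurrence of $\sigma$, put $h(y,2m-D)=t$.
\item For all sufficiently large $|y|$, put $h(y,k)=-d_k\sgn y$.
\end{itemize}
These values are consistent and $1$-Lipschitz. Between the first two kinds of sites this is Lemma~\ref{lem:occ}, and otherwise it is clear. They also satisfy $h(y,k)\equiv k\pmod 2$. Extend $h$ to all sites by $h(P)=\min_{P'}(h(P')+\mathrm{dist}(P,P'))$, with $P'$ prescribed. This preserves both properties, so
\begin{equation}\label{eq:height}
|h(y,k)-h(y\pm1,k+1)|=1.
\end{equation}

For $m<k<n$, say that row $k$ has a parameter at $y$ with sign $\varepsilon$ if $h(y-1,k)-h(y+1,k)=2\varepsilon$. Let $J_k$ be the number of these parameters. They define a discrete series $\delta_k$ for a space of dimension $J_k$ and signature difference $d_k$. The parameters of rows $n$ and $m$ are those of $\pi$ and $\sigma$, counted with multiplicity, so $J_n\le n$ and $J_m\le m$. If $J_k\le k$ for all $k$, there are regular representations $\tau_k$ of $G_k$ with cores $\delta_k$. Equation \eqref{eq:height} and the prescribed values in rows $n-1$ and $m+1$ then give exactly the alternation in (d).

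It remains to arrange that $J_k\le k$. Among the extensions satisfying \eqref{eq:height}, choose one with $\sum J_k$ minimal. The parameters of rows $k+1$ and $k-1$ cut the line into $J_{k+1}+J_{k-1}+1$ intervals, some possibly empty. The quantity
\[
\tfrac12\bigl(h(y,k+1)-h(y,k-1)\bigr)\in\{0,\pm1\}
\]
is constant on each interval and changes parity at each of these parameters. Row $k$ can have a parameter only where it vanishes. Row $k$ also has at most one parameter in each interval, since two consecutive ones would have opposite signs and could be cancelled without changing a prescribed value. So the even integers $u_k=J_k-k$ satisfy
\[
u_k\le\tfrac12(u_{k+1}+u_{k-1})+
\begin{cases}1&\text{if }d_{k+1}=d_{k-1},\\0&\text{otherwise.}\end{cases}
\]
By our choice of flag, the first case occurs for at most one $k$.

Suppose that $u=\max u_k>0$. The first and the last index at which $u$ is attained lie strictly between $m$ and $n$. Each has a neighbour with value at most $u-2$, so each is the exceptional index. They therefore coincide, and the inequality reads $u\le u-1$. This contradiction completes the proof of Prop.~\ref{prop:chain}.

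\end{document}
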